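\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{_{\mathrm{fin}}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\N}{\mathcal{N}}
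\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Rr}{\mathscr{R}}
\newcommand{\md}{\mathfrak{d}}
\newcommand{\me}{\mathfrak{e}}
\newcommand{\mf}{\mathfrak{f}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\ml}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\mn}{\mathfrak{n}}
\newcommand{\mo}{\mathfrak{o}}
\newcommand{\mpr}{\mathfrak{p}}
\newcommand{\sm}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[The sup-norm problem beyond the fourth moment]{The sup-norm problem for $\GL(2)$ over number fields beyond the fourth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $L^2$-normalized cuspidal newform on $\GL(2)$ over a number field, with square-free level $\mn$, trivial central character and bounded archimedean parameters, has sup-norm $O((\N\mn)^{1/4-\delta})$. Here $\delta>0$ depends only on the degree of the field. The exponent $1/4$ is a convexity barrier, and the result is new already over the rationals, where it yields subconvex bounds for all additive twists and modular symbols. The proof amplifies the theta kernel by means of a hidden symmetry of closed $\SL_2$-orbits in the space of symplectic lattices.
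\end{abstract}

\maketitle

\section{Introduction}

\subsection{The sup-norm problem in the level aspect}
How much of its mass can an automorphic form put near one point? Iwaniec and Sarnak~\cite{IS} discovered that for Hecke eigenfunctions of large Laplace eigenvalue, arithmetic gives a better answer than local analysis. We study the same question when the eigenvalue stays bounded and the underlying space grows.

Let $\phi$ be a cuspidal newform for $\Gamma_0(N)$ with $N$ square-free, normalized so that $\|\phi\|_2=1$ for the invariant probability measure. The local bound is $\|\phi\|_\infty\ll N^{1/2+\eps}$. Blomer and Holowinsky~\cite{BHo} were the first to lower the exponent, and Harcos and Templier~\cite{HT} reached $1/3$ with the amplified pre-trace formula. Blomer, Harcos, Maga and Mili\'cevi\'c~\cite{BHMM} obtained the exponent $1/3$ over every number field.

A different method was introduced by Steiner~\cite{St1} and by Khayutin and Steiner~\cite{KS}. It recognizes the fourth moment of the values at a point, over the whole family of forms, in the $L^2$-norm of a theta series. In this way Khayutin, Nelson and Steiner~\cite{KNS} proved over $\QQ$ that
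\begin{equation}\label{KNS}
\|\phi\|_\infty\ll_\eps N^{1/4+\eps};
\end{equation}
see \cite{St2} for the dependence on the eigenvalue. To our knowledge, this is the best bound available for square-free level. Smaller exponents are known in the rather different depth aspect~\cite{HS}.

\subsection{Beyond the fourth moment}
There are two reasons to regard \eqref{KNS} as a barrier. First, it comes from an essentially sharp bound for a fourth moment over about $N$ forms, by dropping all terms but one. Second, the central value $L(1/2,\phi)$ is a period of $\phi$, and \eqref{KNS} translates into the convexity bound for it. Any smaller exponent therefore contains the subconvexity theorem of Duke, Friedlander and Iwaniec~\cite{DFI}. Their proof amplifies the fourth moment, which requires an asymptotic evaluation of a shifted convolution sum. At a general point, the corresponding problem asks for the zeros of a quadratic form in eight variables, with large coefficients, in a short box. The method of \cite{KNS} bounds their number from above, which is not enough for amplification.

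We avoid this counting problem. The theta series $\Theta$ attached to a point is the restriction of a Siegel theta function to a closed $\SL_2$-orbit, of volume about $N$, in the space of symplectic lattices of rank $8$. So large an orbit must pass very close to itself. Two nearby generic points on it are related by an integral symplectic transformation $\gamma$, and the inner products of theta series with small congruence conditions are almost invariant under $\gamma$. We can arrange that $\gamma$ does not normalize $\SL_2$. Since $\gamma$ has polynomial size, this persists modulo almost every prime $\ml$ of norm about $N^\kappa$, for a small fixed $\kappa>0$. At each such prime the new symmetry singles out a piece $\Theta_\ml$ of a Hecke translate of $\Theta$, and these pieces are \emph{almost orthogonal}. They form our amplifier.

The pairing of $\Theta_\ml$ with $\phi$ is a multiple of $\phi(g)^2$, up to the contribution of a curve in $\mathbb{P}^1\times\mathbb{P}^1$ over the residue field. We know nothing about this curve, but its contribution is controlled by the values of $\phi$ at the Hecke neighbors of $g$. The outcome is a sub-mean value inequality for $|\phi|$ (Lemma~\ref{submean}), and the theorem follows by iterating it.

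The principle that nearby generic points produce additional invariance is due to Margulis and Ratner. We take from Einsiedler, Margulis and Venkatesh~\cite{EMV} the use of the spectral gap on the orbit to find such points. Their equidistribution theorem requires a finite centralizer, and its extension in \cite{ELMW} concerns compact quotients, so neither covers our orbit. However, one step of their argument suffices for us, with reduction modulo many primes in place of a closing lemma. The theta identity in Section~\ref{sec-theta} is a form of Shimizu's~\cite{Sh}, and its use for sup-norms comes from \cite{St1,KS,KNS}. The expansion of $|\Theta|^2$ as a lattice sum is classical. Our use of it, and of the splitting into scalar and traceless matrices, is influenced by Nelson~\cite{Ne}. The lattices $R(\me)$ below appear in \cite{KNS}, and the treatment of Atkin--Lehner operators follows \cite{HT,BHMM}.

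\subsection{Main results}
Let $F$ be a number field of degree $n$. By a \emph{newform} of level $\mn$ we mean a $K_0(\mn)$-invariant vector $\phi$ in a cuspidal automorphic representation of $\GL_2$ over $F$ of conductor $\mn$, lying in a single type under the standard maximal compact subgroup $K_\infty$ of $\SL_2(F_\infty)$. Such a vector is an eigenfunction of the standard elliptic Laplacian on the group $\SL_2(F_\infty)$. A bound for its eigenvalue amounts to a bound for the spectral parameters and the $K_\infty$-type. Spherical Hecke--Maa{\ss} newforms and holomorphic Hilbert newforms are the main examples.

\begin{theorem}\label{main}
There is a constant $\delta=\delta(n)>0$ with the following property. Let $\phi$ be an $L^2$-normalized newform on $\GL_2$ over $F$ of square-free level $\mn$, trivial central character, and Laplace eigenvalue at most $T$. Then
\[\|\phi\|_\infty\ll_{F,T}(\N\mn)^{1/4-\delta}.\]
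\end{theorem}

The supremum is taken over the entire space, including the cusps. The constant $\delta$ is effective but very small, and we make no claim about the dependence on $T$. Over $\QQ$, the theorem improves the uniform version of Wilton's estimate given in \cite{KNS}.

\begin{corollary}\label{wilton}
There is an absolute constant $\delta>0$ with the following property. Let $f(z)=\sum_m\lambda(m)m^{(k-1)/2}e^{2\pi imz}$ be a holomorphic newform of weight $k$ for $\Gamma_0(N)$, with $N$ square-free and $\lambda(1)=1$. Then, uniformly in $\alpha\in\RR$ and $M\geq 1$,
\[\sum_{m\leq M}\lambda(m)e^{2\pi im\alpha}\ll_k N^{1/4-\delta}M^{1/2}\log(2M).\]
If $k=2$, then for every reduced fraction $a/c$ with $c\geq 1$,
\[\int_{a/c}^{i\infty}f(z)\,dz\ll N^{1/4-\delta}\log(2c).\]
\end{corollary}

\begin{convention}
We write $N:=\N\mn$. Implied constants may depend on $F$ and $T$, while exponents written as $O(1)$ depend only on $n$. The notation $A\lle B$ means that $A\ll_\eps N^\eps B$ for every $\eps>0$.
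\end{convention}

\section{Basic setup and notation}

Let $\mo$, $\md$ and $\Aa=F_\infty\times\Aa\fin$ be the ring of integers, the different and the adele ring of $F$. Let $\hat\mo$ be the closure of $\mo$ in $\Aa\fin$, and fix a finite idele $\partial$ generating $\md$. We write $|\cdot|_v$ and $|\cdot|_\Aa$ for the local and global modules, $\varpi_\mpr$ for a uniformizer, and $\psi$ for the standard character of $\Aa/F$, which has conductor $\md^{-1}$. Put $u(b):=\sm1b01$, $a(y):=\sm y001$, and
\[R:=\bigl\{\sm abcd\in\M_2(\hat\mo):c\in\mn\hat\mo\bigr\},\qquad K_0:=R^\times.\]
For $\me\mid\mn$, let $\Pi_\me$ be the Atkin--Lehner element with components $\sm01{\varpi_\mpr}0$ at $\mpr\mid\me$ and $1$ elsewhere. We set $R(\me):=\Pi_\me^{-1}R$ and $R^\sharp:=R(\mn)$. The lattices $R(\me)$ and $R(\mn/\me)$ are dual to each other under
\[(x,y):=\det(x+y)-\det x-\det y.\]

We write $G:=\SL_2$. The spaces $X:=\PGL_2(F)\backslash\PGL_2(\Aa)$ and $[G]:=G(F)\backslash G(\Aa)$ carry their invariant probability measures, and $\Rr$ denotes right translation. We shall use the group
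\[K:=G(\Aa\fin)\cap a(\partial)^{-1}K_0\,a(\partial),\qquad\Gamma:=G(F)\cap K.\]
By strong approximation, $[G]/K=\Gamma\backslash G(F_\infty)$. The map $h\mapsto ha(\partial)^{-1}$ sends this space onto one of the $O(1)$ connected components of $X/K_0$, which all have the same measure. Hence
\begin{equation}\label{transfer}
\int_{[G]}f\bigl(ha(\partial)^{-1}\bigr)\,dh\ll\int_Xf\qquad\text{for $f\geq 0$ on $X/K_0$.}
\end{equation}

Let $\pi$ be the representation generated by $\phi$, and let $\lambda(\mm)$ be its normalized Hecke eigenvalues. For $\mpr\mid\mn$ we have $\Rr(\Pi_\mpr)\phi=\epsilon_\mpr\phi$ with $\epsilon_\mpr=\pm1$, and $\lambda(\mpr^i)=(-\epsilon_\mpr)^i(\N\mpr)^{-i/2}$. Each $V$ in the Kirillov model of $\pi_\infty$, and in particular each $V\in C_c^\infty(F_\infty^\times)$, gives a $K_0$-invariant vector $\phi^V\in\pi$ with
\begin{equation}\label{fourier}
\phi^V\bigl(u(b)a(y)\bigr)=\rho\sum_{\alpha\in F^\times}\frac{\lambda(\alpha y\fin\md)}{\sqrt{\N(\alpha y\fin\md)}}V(\alpha y_\infty)\psi(\alpha b).
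\end{equation}
We choose $\rho>0$ so that $\phi=\phi^W$ with $W$ of norm $1$ in $L^2(F_\infty^\times)$. The bounds of Hoffstein--Lockhart~\cite{HL} and Iwaniec~\cite{Iw}, in their versions over number fields (see \cite{Ma} and \cite[Section~8]{BHMM}), give
\begin{equation}\label{rho}
\rho^{\pm1}\lle 1,\qquad\sum_\mm|\lambda(\mm)|^2(\N\mm)^{-1-\eps}\ll_\eps N^\eps.
\end{equation}

By Blomer and Brumley~\cite{BB}, the local components of cuspidal representations are tempered up to the exponent $\vartheta:=7/64$. We need three consequences.

First, by \cite[Prop.~3.2.3]{MV}, the function $W$ satisfies
\begin{equation}\label{whittaker}
W(y)\ll\prod_{v\mid\infty}\min\bigl(|y|_v^{1/3},|y|_v^{-2}\bigr).
\end{equation}
The same holds for any fixed invariant derivative of $W$, and for the translates of $W$ by the maximal compact subgroup of $\GL_2(F_\infty)$.

Second, let $L_0^2([G])$ be the orthogonal complement of the constants. If $f\in L^2_0([G])$ is $G(\mo_\ml)$-invariant and $b\in F_\ml$ has $|b|_\ml\geq 1$, then
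\begin{equation}\label{coefficient}
\langle\Rr(u(b))f,f\rangle\ll\bigl(1+|\mathrm{ord}_\ml\,b|\bigr)|b|_\ml^{2\vartheta-1}\|f\|_2^2.
\end{equation}

Third, there is a symmetric, compactly supported, bi-$K_\infty$-invariant probability measure $\nu$ on $G(F_\infty)$, depending only on the signature of $F$, such that
\begin{equation}\label{gap}
\|\Rr(\nu)\|\leq 1/2\qquad\text{on $L^2_0([G])$ and on $\pi$.}
\end{equation}

Finally, we recall some geometry of numbers. An \emph{adelic norm} on an $r$-dimensional $F$-space $E$ is a family of norms $\|\cdot\|_v$ on $E\otimes F_v$, homogeneous with respect to $|\cdot|_v$, which come from inner products at the archimedean places and from an $\mo$-lattice at the other places. The height $H(x):=\prod_v\|x\|_v$ depends only on the line $Fx$, and $H(E)$ denotes the height of $\bigwedge^rE$. The $rn$ successive minima of the lattice fall into $r$ blocks of $n$ comparable numbers (cf.\ \cite[Lemma~5]{BHMM}). Let $m_1\leq\dots\leq m_r$ be the products over these blocks. The theorems of Minkowski and Mahler, together with the unit theorem and the finiteness of the class number, give
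\begin{gather}
m_1\asymp\min_{x\neq0}H(x),\qquad m_1\cdots m_r\asymp H(E),\qquad m_r(E)\,m_1(E^\ast)\asymp1,\label{minima}\\
\#\{x\in E:\text{$\|x\|_v\leq|t|_v$ for all $v$}\}\asymp\prod_i\max\bigl(1,|t|_\Aa/m_i\bigr),\qquad t\in\Aa^\times.\label{box}
\end{gather}
All lines of height at most $Z$ have nonzero points in one such box with $|t|_\Aa\asymp Z$. In particular,
\begin{equation}\label{lines}
\#\{\text{lines of height at most $Z$}\}\ll1+Z^2/H(E)\qquad\text{if $r=2$.}
\end{equation}
The kernel of a nonzero $\eta\in E^\ast$ has height $\asymp H(E)H(\eta)$.

\section{The Fourier bound}

With the standard height $H$ on row vectors, we define for $g\in\GL_2(\Aa)$
\[\height(g):=\max_{0\neq r\in F^2}\frac{|\det g|_\Aa}{H(rg)^2},\qquad\height^\ast(g):=\max_{\me\mid\mn}\height(g\Pi_\me),\qquad B:=\height^\ast\Bigl(1+\frac{\height^\ast}N\Bigr).\]
Right translation by $a(\partial)$ changes these functions by bounded factors. By reduction theory and \eqref{transfer}, we have $\height\gg1$ and
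\begin{equation}\label{cuspvolume}
\vol\{h\in[G]:\height^\ast(h)>Z\}\lle1/Z.
\end{equation}
We put $\tilde\phi(h):=\phi(ha(\partial)^{-1})$. This is a right $K$-invariant cusp form on $[G]$.

\begin{lemma}\label{fourierlemma}
We have $|\phi(g)|^2\lle N/\height^\ast(g)$ for all $g$, and $\int_{[G]}B\,|\tilde\phi|^2\lle1$.
\end{lemma}

\begin{proof}
Recall that $|\phi|$ is right invariant under $K_0$ and all $\Pi_\me$. By the Bruhat decomposition modulo $\mn$, every element of $\GL_2(\hat\mo)$ lies, up to the center, in $u(\hat\mo)a(\varpi_\me)\Pi_\me K_0$ for some $\me\mid\mn$, where $\varpi_\me:=\prod_{\mpr\mid\me}\varpi_\mpr$. So the Iwasawa decomposition gives $|\phi(g)|=|\phi(u(b)a(y)k_\infty)|$, with $k_\infty$ in the maximal compact subgroup and $|y|_\Aa\geq\height^\ast(g)/N\gg1/N$. By \eqref{whittaker}, the generators $\alpha$ of a fixed fractional ideal contribute $\ll_\eps|\alpha y_\infty|_\Aa^{-1/2-\eps}$ to the sum of the Whittaker function. Hence \eqref{fourier} and \eqref{rho} give
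\[\phi(g)\ll_\eps\rho\,|y|_\Aa^{-1/2-\eps}\sum_\mm|\lambda(\mm)|(\N\mm)^{-1-\eps},\]
and the first claim follows.

For $1<\sigma\leq2$, the function $\height^\sigma$ is majorized by the spherical Eisenstein series with parameter $\sigma$. Unfolding this series, and using the same decomposition of $\GL_2(\hat\mo)$ together with Parseval's identity, we obtain
\[\int_X|\phi|^2\height^\sigma\ll\rho^2\sum_{\me\mid\mn}(\N\me)^{\sigma-1}\sum_\mm|\lambda(\mm)|^2(\N\mm)^{-\sigma}.\]
The same bound holds with $\height(g\Pi_\me)$ in place of $\height(g)$. The cases $\sigma=1+\eps$ and $\sigma=2$, combined with \eqref{rho} and \eqref{transfer}, yield the second claim.
\end{proof}

In particular, Theorem~\ref{main} holds for bounded $N$. From now on we assume that $N$ is large.

\section{The theta identity}\label{sec-theta}

For a Schwartz--Bruhat function $\Phi$ on $\M_2(\Aa)$ and a matrix $m$ with rows $m_1,m_2$, put
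\[\hat\Phi(m):=\int_{\Aa^2}\Phi\binom r{m_2}\psi(m_1\wedge r)\,dr,\]
where $\wedge$ is the determinant of two rows and $dr$ is self-dual. The Weil representation $\omega$ of $G(\Aa)$ attached to the quadratic form $\det$ is given by $(\omega(h)\Phi)\hat{\ }(m)=\hat\Phi(h^{-1}m)$. In particular,
\begin{equation}\label{weil}
\omega(u(b))\Phi(x)=\psi(b\det x)\Phi(x),\qquad\omega\sm t00{1/t}\Phi(x)=|t|_\Aa^2\Phi(tx).
\end{equation}
It commutes with the substitutions $x\mapsto g_1^{-1}xg_2$, where $\det g_1=\det g_2$. For such pairs in $\GL_2(\Aa)$ we define
\[\Theta(h;\Phi,g_1,g_2):=\sum_{x\in\M_2(F)}(\omega(h)\Phi)(g_1^{-1}xg_2),\qquad J(\Phi,g_1,g_2):=\int_{[G]}\Theta(h;\Phi,g_1,g_2)\tilde\phi(h)\,dh.\]

We make two preparations. Translating $\phi$ by $a(\pm1)$ at the real places, we may assume that the $L^2$-mass of $W$ on the squares in $F_\infty^\times$ is $\gg1$. By \eqref{whittaker}, a fixed smooth cutoff of $W$ then gives a function $V$, compactly supported on the squares, with $\langle V,W\rangle\gg1$.

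Next, the $K_\infty$-types of $\pi_\infty$ have multiplicity one. So for a suitably normalized matrix coefficient $e$ on $K_\infty$, the operator $\Rr(e)$ is the orthogonal projection of $\pi^{K_0}$ onto $\CC\phi$. Convolving $e$ with an approximate identity and rescaling, we obtain $\beta\in C_c^\infty(G(F_\infty))$, invariant under the center, such that
\begin{equation}\label{beta}
\Rr(\beta)\phi=\phi.
\end{equation}
The supports and derivatives of $V$, $e$ and $\beta$ are bounded in terms of $F$ and $T$.

\begin{lemma}\label{thetalemma}
There is a function $\Phi_\infty^\flat$, lying in a bounded subset of the Schwartz space of $\M_2(F_\infty)$ that depends only on $F$ and $T$, such that
\[\Phi:=\Phi_\infty\otimes N^{1/2}\one_R,\qquad\Phi_\infty:=\Phi_\infty^\flat-\omega(\nu)\Phi_\infty^\flat,\]
satisfies $J(\Phi,g_1,g_2)=c_\phi\,\phi(g_1)\phi(g_2)$ whenever $\det g_1=\det g_2$. Here $|c_\phi|^{-1}\lle N^{1/2}$.
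\end{lemma}

\begin{proof}
We first consider $\Phi^0=\Phi^0_\infty\otimes N^{1/2}\one_R$, where $\hat\Phi^0_\infty$ is supported on $F_\infty^\times G(F_\infty)$ and
\[\hat\Phi^0_\infty(sm):=|s|_\Aa^{-2}V(s^2)\beta(m^{-1}),\qquad s\in F_\infty^\times,\quad m\in G(F_\infty).\]
The partial Fourier transform of $\one_R$ is a constant multiple of $\one_{a(\partial)^{-1}R}$.

Let $g_1=u(b)a(y)$ and $\det g_2=y$. The partial Fourier transform of $x\mapsto\Phi^0(g_1^{-1}xg_2)$ is $|y|_\Aa\psi(b\det m)\hat\Phi^0(mg_2)$, so Poisson summation gives
\[\Theta(h;\Phi^0,g_1,g_2)=|y|_\Aa\sum_{m\in\M_2(F)}\psi(b\det m)\hat\Phi^0(h^{-1}mg_2).\]
The singular matrices do not contribute to $J$, because $\tilde\phi$ is cuspidal. The others form free $G(F)$-orbits represented by the matrices $a(\alpha)$. We unfold and substitute $m=a(\partial)h^{-1}a(\alpha)g_2$. Up to a constant depending on $F$, we find that $J(\Phi^0,g_1,g_2)$ equals
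\[N^{1/2}\sum_{\alpha\in F^\times}\psi(\alpha b)\,|\alpha y\partial|_\Aa\int_{\det m=\alpha y\partial}(\hat\Phi_\infty^0\otimes\one_R)(m)\,\phi(g_2m^{-1})\,dm.\]

The integral, with the factor in front of it, is a product of local operators applied to $\phi$. By \eqref{beta}, the archimedean one is multiplication by $V(\alpha y_\infty)$. At $\mpr$, let $i$ be the order of $\alpha y\partial$. The local operator is $\vol(K_{0,\mpr}\cap G(F_\mpr))(\N\mpr)^{-i}$ times the sum over the $K_{0,\mpr}$-cosets in $R_\mpr$ with determinant of order $i$. This sum acts on $\phi$ by $(\N\mpr)^{i/2}\lambda(\mpr^i)$. For $\mpr\nmid\mn$, that is the definition of $\lambda(\mpr^i)$. For $\mpr\mid\mn$, the cosets correspond to the edges of the Bruhat--Tits tree within distance $i$ of the base edge. As $\phi$ is new, they contribute $\epsilon_\mpr^i(1-2+2-\dots+2(-1)^i)=(-\epsilon_\mpr)^i$, as required.

Comparing with \eqref{fourier} and using \eqref{rho}, we conclude that
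\[J(\Phi^0,g_1,g_2)=c\,\phi^V(g_1)\phi(g_2),\qquad|c|^{-1}\lle N^{1/2}.\]
Both sides are continuous, and they are invariant under the diagonal actions of the center, of $\GL_2(F)$ on the left and of $K_0$ on the right. By weak approximation, the matrices $u(b)a(y)$ have dense image in $X/K_0$. Hence the identity holds whenever $\det g_1=\det g_2$.

Now put $\Phi^\flat_\infty(x):=\int_{K_\infty}e(k)\Phi_\infty^0(k^{-1}x)\,dk$. This replaces $\phi^V$ by $\langle V,W\rangle\phi$. Finally, $\Rr(\nu)\phi=c'\phi$ with $|c'|\leq1/2$ by \eqref{gap}, and passing from $\Phi_\infty^\flat$ to $\Phi_\infty$ multiplies $J$ by $1-c'$.
\end{proof}

From now on we fix $g\in\GL_2(\Aa)$, and we take $g_1=g_2=g$ unless stated otherwise. We drop these variables from the notation, and we write $\Theta(h):=\Theta(h;\Phi)$. Put
\[\V:=g^{-1}\M_2(F)g\subset\M_2(\Aa),\qquad\W:=\V\oplus\V=\V\otimes F^2.\]
We write the elements of $\W$ as rows $w=[x,x']$, on which $G$ acts from the right. This action preserves the symplectic form $\langle[x,x'],[y,y']\rangle:=(x,y')-(x',y)$. For two Schwartz--Bruhat functions $\Phi_1,\Phi_2$, let
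\begin{equation}\label{ambiguity}
A[x,x']:=\int_{\M_2(\Aa)}\Phi_1(y+x/2)\overline{\Phi_2(y-x/2)}\,\psi((x',y))\,dy.
\end{equation}
Applying $\omega(h)$ to both functions replaces $A(w)$ by $A(wh)$. So Poisson summation gives
\begin{equation}\label{square}
\Theta(h;\Phi_1)\overline{\Theta(h;\Phi_2)}=\sum_{w\in\W}A(wh).
\end{equation}

For $\Phi_1=\Phi_2=\Phi$, the archimedean factor of $A$ is a Schwartz function $A_\infty$ with bounded seminorms. The finite factor is $O(1)$, it is supported on the $K$-invariant self-dual lattice
\[\Omega:=R\oplus\partial^{-1}R^\sharp,\]
and it is invariant under $2\Omega$. This leads us to the lattices
\[\Lambda_h:=\{(wh)_\infty:w\in\W,\ (wh)\fin\in\Omega\}\subset\M_2(F_\infty)^2,\qquad h\in[G],\]
which have rank $8n$ and covolume $\asymp1$. With the Euclidean length $|\cdot|$ we put
\[\Psi(h):=\sum_{w\in\Lambda_h}e^{-|w|^2}.\]
Then $\Psi(h)$ is comparable to the number of points of $\Lambda_h$ in the unit ball, and a ball of radius $r\geq1$ contains $O(r^{8n}\Psi(h))$ points. In particular, $|\Theta|^2\ll\Psi$. The same bound holds with $\Phi_\infty^\flat$ in place of $\Phi_\infty$.

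\section{Geometry of numbers}

In this section we show that the region where $\Psi$ is large contributes little to $J$. We put
\[\Delta:=1+\height^\ast(g)/N^{1/2},\]
and we assume that $\Delta\leq N$. For $\me\mid\mn$, the lattice $R(\me)$ and the standard archimedean norms define an adelic norm $\|\cdot\|_{\me,v}$ on $\V$. We denote the corresponding height by $H_\me$.

\begin{lemma}\label{boxlemma}
Let $t\in\Aa^\times$ and $Z:=(\N\me)|t|_\Aa^2$. The number of nonzero $x\in\V$ with $\|x\|_{\me,v}\leq|t|_v$ for all $v$ is $\ll\Delta^2Z(1+Z/N)$, and it is zero unless $Z\gg\Delta^{-2}$. Consequently,
\begin{equation}\label{linesum}
\sum_{\substack{\text{lines }Fx\subset\V\\H_\me(x)\ll1}}\frac1{(\N\me)H_\me(x)^2}\lle\Delta^2.
\end{equation}
\end{lemma}

\begin{proof}
We claim that $(\N\me)H_\me(x)^2\gg\Delta^{-2}$ for $x\neq0$. If $\det x\neq0$, this follows from the product formula. Otherwise, $x$ acts on rows by $s\mapsto(\det g)^{-1}(s\wedge s_1)s_2$, with $s_1,s_2\in F^2g$. At a given place $v$, put $y_i:=|\det g|_v/\|s_i\|_v^2$. Then $\|x\|_{\me,v}^2=1/(y_1y_2)$ for $v\nmid\mn$.

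For $v=\mpr\mid\mn$, put also $y_i':=|\det g\Pi_\mpr|_v/\|s_i\Pi_\mpr\|_v^2$, so that $y_i'/y_i=(\N\mpr)^{\pm1}$. A matrix $m$ lies in $R_\mpr$ if and only if $m$ and $\Pi_\mpr^{-1}m\Pi_\mpr$ are integral. It lies in $R^\sharp_\mpr$ if and only if $\Pi_\mpr m$ and $m\Pi_\mpr$ are integral. Therefore
\[\|x\|_{\mo,\mpr}^2=\max\Bigl(\frac1{y_1y_2},\frac1{y_1'y_2'}\Bigr),\qquad(\N\mpr)\|x\|_{\mn,\mpr}^2=\max\Bigl(\frac1{y_1'y_2},\frac1{y_1y_2'}\Bigr).\]
Taking geometric means, we see that both quantities are at least $\N\mpr/(\max(y_1,y_1')\max(y_2,y_2'))$. The product over all places gives $(\N\me)H_\me(x)^2\geq N/\height^\ast(g)^2$, and the claim follows.

Let $\mu_i:=(\N\me)^{1/2}m_i$ for $1\leq i\leq4$. We have $H_\me(\V)\asymp N/(\N\me)^2$. By \eqref{minima} and the claim for $\me$ and $\mn/\me$,
\[\mu_1\gg\Delta^{-1},\qquad\mu_1\mu_2\mu_3\mu_4\asymp N,\qquad\mu_4\ll\Delta N^{1/2}.\]
If the box contains a nonzero point, then $Z\gg\Delta^{-2}$, and \eqref{box} bounds the count by $O(\Delta^2Z+\Delta Z^{3/2}N^{-1/2}+Z^2/N)$. This proves the first statement, and \eqref{linesum} follows by dyadic summation.
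\end{proof}

Let $\Lambda_h'$ be the sublattice of $\Lambda_h$, of index $O(1)$, obtained by replacing $\Omega$ with $R\oplus R^\sharp$. The \emph{rank} of $[x,x']\in\W$ is the dimension of $Fx+Fx'$. We denote by $M_i(h,t)$ the number of points of $\Lambda_h'$ of length at most $t$ that come from elements of rank $i$.

\begin{lemma}\label{rankone}
We have $M_1(h,1)\lle\Delta^4B(h)$.
\end{lemma}

\begin{proof}
The elements of rank one are $x\otimes r$, with $x\in\V$ nonzero and $r$ running through representatives of the lines in $F^2$. Given $r$, let $\me$ be the product of the primes $\mpr\mid\mn$ at which the first coordinate of $rh$ is strictly smaller than the second. If $x\otimes r$ is counted, then $\|x\|_{\me,v}\|rh\|_v\leq1$ for all $v$. We apply Lemma~\ref{boxlemma} with
\[Z=\frac{\N\me}{H(rh)^2}=\frac{|\det\Pi_\me|_\Aa}{H(rh\Pi_\me)^2}\leq\height^\ast(h).\]
Thus each line contributes $O(\Delta^2B(h))$, and only the lines with $Z\gg\Delta^{-2}$ contribute at all. By \eqref{lines}, there are $O(\Delta^2)$ such lines for each $\me$.
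\end{proof}

\begin{lemma}\label{ranktwo}
For $0<t\leq1$ we have $\int_{[G]}M_2(h,t)\,dh\lle\Delta^2t^{4n}$.
\end{lemma}

\begin{proof}
Let $\V_0$ be the traceless part of $\V$. To $w=[x,x']$ we attach
\[\zeta=[\xi,\eta]\in\V_0\oplus\V_0,\qquad\xi:=xx'-x'x,\qquad\eta:=\tr(x)x'-\tr(x')x.\]
Then $(\xi,\eta)=0$, and $x\wedge x'\mapsto\zeta$ defines an isomorphism $\bigwedge^2\V\to\V_0\oplus\V_0$. So $G(F)$ acts freely on the elements of rank two, and an orbit is determined by its $\zeta\neq0$. After unfolding, the integral is $\ll\sum_\zeta\prod_vI_v(\zeta)$. Here $I_v(\zeta)$ is the volume of the set of $h\in G(F_v)$ for which $wh$ satisfies the local condition at $v$, and $G(\mo_\mpr)$ has volume $1$.

For $v\mid\infty$, we may take $x$ and $x'$ orthogonal and of equal length. The Cartan decomposition then shows that $I_v(\zeta)\ll|t|_v^2/\|\zeta\|_v$, and that $I_v(\zeta)=0$ unless $\|\zeta\|_v\ll|t|_v^2$.

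For $v=\mpr$, let $P_0\subseteq P_1$ be the intersections of $F_\mpr x+F_\mpr x'$ with $R_\mpr$ and $R_\mpr^\sharp$. Choose $x_0\in P_0$ and $x_1\in P_1$ such that $x_0\wedge x_1$ generates $P_0\wedge P_1$, and write $x\wedge x'=c\,x_0\wedge x_1$. Then $I_\mpr(\zeta)=0$ unless $c\in\mo_\mpr$. There are two cases.
\begin{itemize}
\item If $P_0=P_1$ or $P_0=\mpr P_1$, then $I_\mpr(\zeta)$ is the number of sublattices of index $|c|_\mpr^{-1}$ in $\mo_\mpr^2$. It is at most $2|c|_\mpr^{-1}$, and it equals $1$ when $c$ is a unit. Both components of $\zeta/c$ lie in $R_\mpr$, since $\mpr R_\mpr^\sharp R_\mpr^\sharp\subseteq R_\mpr$ and $\tr R_\mpr^\sharp\subseteq\mo_\mpr$.
\item Otherwise $\mpr\mid\mn$ and $[P_1:P_0]=\N\mpr$. Now we are counting cosets in an Eichler order, as in the proof of Lemma~\ref{thetalemma}, and $I_\mpr(\zeta)\leq4|c|_\mpr^{-1}/\N\mpr$. Both components of $\zeta/c$ lie in $R_\mpr^\sharp$.
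\end{itemize}
Let $\me$ be the product of the primes of the second kind. Then $\zeta\in R(\me)\oplus R(\me)$. By Lemma~\ref{boxlemma}, the product of the numbers $|c|_\mpr^{-1}$ is $\ll1/H_\me(\zeta)\ll N^{O(1)}$. So the factors $2$ and $4$ contribute $\lle1$, and
\[\prod_vI_v(\zeta)\lle\frac{t^{2n}}{(\N\me)H_\me(\zeta)}.\]
For a given $\me$, each line $F\zeta$ contains $O(t^{2n}/H_\me(\zeta))$ relevant points. It therefore suffices to show that
\begin{equation}\label{planesum}
\sum_{\substack{\text{lines }F\zeta,\ (\xi,\eta)=0\\H_\me(\zeta)\ll1}}\frac1{H_\me(\zeta)^2}\lle\Delta^2\,\N\me.
\end{equation}

The lines with $\xi=0$ or $\eta=0$ are covered by \eqref{linesum}. For the others we fix the lines $F\xi$ and $F\eta$, and we may assume by symmetry that $H_\me(\eta)\leq H_\me(\xi)\ll1$. We have $H_\me(\zeta)^2\geq H_\me(\xi)H_\me(\eta)$. So \eqref{lines}, applied to the plane $F\xi\oplus F\eta$, bounds the contribution of this pair of lines by $\lle1/(H_\me(\xi)H_\me(\eta))$.

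Next we sum over the lines $F\xi$ in the plane $\eta^\perp\subset\V_0$. This plane has height $\asymp N(\N\me)^{-2}H_{\mn/\me}(\eta)$, because the traceless parts of $R(\me)$ and $R(\mn/\me)$ are dual up to bounded index. By \eqref{lines} again, the contribution of $F\eta$ is
\[\lle\frac1{H_\me(\eta)^2}+\frac{(\N\me)^2}{N\,H_\me(\eta)H_{\mn/\me}(\eta)}.\]
We sum the first term by \eqref{linesum}. For the second term, let $\mf$ be the product of the primes at which $\|\eta\|_{\mo,\mpr}\neq\|\eta\|_{\mn,\mpr}$. The ratio of these two norms is then $\N\mpr$. Hence
\[H_\me(\eta)H_{\mn/\me}(\eta)=(\N\mf)H_\mf(\eta)^2,\qquad H_\mf(\eta)\leq H_\me(\eta)\ll1.\]
Applying \eqref{linesum} for each $\mf\mid\mn$, we obtain \eqref{planesum}.
\end{proof}

\begin{lemma}\label{tail}
For $1\leq Z\leq N$ we have
\[\vol\{\Psi>Z\}\lle\Delta^4/Z,\qquad\int_{\Psi>Z}\Psi^{1/2}|\tilde\phi|\lle\Delta^3Z^{-1/16}.\]
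\end{lemma}

\begin{proof}
Since $\Psi(h)\ll1+M_1(h,1)+M_2(h,1)$, the first bound follows from Lemmata~\ref{rankone} and \ref{ranktwo} together with \eqref{cuspvolume}.

Up to bounded index, $\Lambda_h'$ is the orthogonal sum of its scalar part and its traceless part. By \eqref{box}, the scalar part has $O(\height(h)^{1/2})$ points in the unit ball. The traceless part has rank $6n$, and the trace to $\QQ$ of the symplectic form is integral and nondegenerate on it. Its sufficiently short vectors therefore span an isotropic subspace, and its $(3n+1)$-st successive minimum is $\gg1$. So shrinking the unit ball to radius $t\leq1$ reduces its number of points by a factor $O(t^{-3n})$ at most. This gives
\[\frac{\Psi(h)}{B(h)}\ll\frac{\height(h)^{1/2}}{t^{3n}B(h)}\bigl(1+M_1(h,1)+M_2(h,t)\bigr)\lle t^{-3n}\bigl(\Delta^4\height(h)^{1/2}+M_2(h,t)\bigr).\]
By \eqref{cuspvolume}, the integral of $\height^{1/2}$ over a set of measure $m$ is $\lle m^{1/2}$. With $t^n=Z^{-1/8}$ we obtain
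\[\int_{\Psi>Z}\Psi/B\lle\Delta^6t^{-3n}Z^{-1/2}+\Delta^2t^n\ll\Delta^6Z^{-1/8}.\]
The Cauchy--Schwarz inequality and Lemma~\ref{fourierlemma} finish the proof.
\end{proof}

\section{A hidden symmetry}\label{sec-symmetry}

Let $\kappa>0$ be sufficiently small in terms of $n$, and put
\[L:=N^\kappa,\qquad Y:=L^{300n}.\]
In this section and the next one we assume that
\begin{equation}\label{bulk}
\Delta\leq L^{1/64}.
\end{equation}
Let $\Pp$ be the set of prime ideals $\ml\nmid2\md\mn$ with $L\leq\N\ml\leq2L$, so that $\#\Pp\asymp L/\log L$.

We fix a smooth function $\chi_0:\RR\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and we put $\chi(h):=\chi_0(\Psi(h)/Y)$. A function $A$ on $\M_2(\Aa\fin)^2$ is \emph{admissible} if it is supported on $q^{-1}\Omega$ and invariant under $q\Omega$ for some positive integer $q\leq L^5$. For such a function we define
\[f_A(h):=\chi(h)\sum_{w\in\W}A\bigl((wh)\fin\bigr)A_\infty\bigl((wh)_\infty\bigr),\qquad\mu(A):=\int_{[G]}f_A.\]

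An $F$-linear automorphism $\gamma$ of $\W$ extends to $\W\otimes_F\Aa=\M_2(\Aa)^2$. We let it act from the right, and we write $A^\gamma(w):=A(w\gamma)$. The functional $\mu$ is visibly invariant under $K$. The next lemma provides a further approximate symmetry.

\begin{lemma}\label{symmetry}
There is a symplectic automorphism $\gamma$ of $\W$ with $\Omega\gamma=\Omega$ and the following properties.
\begin{itemize}
\item[(a)] For every admissible $A$ we have $|\mu(A^\gamma)-\mu(A)|\leq\|A\|_\infty/Y$.
\item[(b)] There are $E\in\mathfrak{sl}_2(\mo)$ and $r\in\{(1,0),(0,1),(1,1)\}$ such that, for all but $O(1)$ primes $\ml\in\Pp$, the reduction to $R_\ml/\ml R_\ml$ of the quadratic form
\begin{equation}\label{Sdef}
S(x):=\bigl\langle(x\otimes r)\gamma^{-1}E\gamma,\,x\otimes r\bigr\rangle
\end{equation}
is not a scalar multiple of $\det$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: generic points.} Let $\mathscr A$ be the set of characteristic functions of the cosets of $q\Omega$ in $q^{-1}\Omega$, for all $q\leq L^5$. It has at most $L^{80n+5}\leq Y$ elements, and they are permuted by every automorphism of $\Omega$. For (a), it suffices to treat $A\in\mathscr A$ with the error $Y^{-2}$.

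For $A\in\mathscr A$ we have $f_A\ll q^{8n}Y\leq Y^2$. By \eqref{gap}, there is an integer $m\asymp\log Y$ such that $\|\Rr(\nu)^mf_A-\mu(A)\|_2\leq Y^{-4}$. We call $h$ \emph{generic} if $\Psi(h)\leq Y$ and
\begin{equation}\label{generic}
\bigl|\Rr(\nu)^mf_A(h)-\mu(A)\bigr|\leq Y^{-3}\qquad\text{for all $A\in\mathscr A$.}
\end{equation}
This condition is right $K$-invariant. By Chebyshev's inequality and Lemma~\ref{tail}, it defines a subset of $\Gamma\backslash G(F_\infty)$ of measure at least $1/2$.

We also need small representatives. The group $\Gamma$ contains the principal congruence subgroup of level $\mn\md$. Every element of $\SL_2(\mo/\mn\md)$ is a product of four elementary matrices, so it has a lift to $\SL_2(\mo)$ of size $N^{O(1)}$. Moreover, a fixed compact set covers three quarters of $\SL_2(\mo)\backslash G(F_\infty)$. Hence the generic points that have a representative $h\in G(F_\infty)$ of size $N^{O(1)}$ form a set of measure at least $1/4$. We only use these points and representatives.

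\emph{Step 2: nearby generic points.} For generic $h$, the shortest nonzero vector of $\Lambda_h$ has length $\gg1/Y$. So $\Lambda_h$ has a $\ZZ$-basis of vectors of length $Y^{O(1)}$. In such a basis, the action of $\mo$ and the symplectic form are described by one of $Y^{O(1)}$ collections of integers. Let $C=C(n)$ be a large constant. We apply the pigeonhole principle to these integers and to the positions of the basis vectors. It yields a set $U$ of generic points, of measure $Y^{-O(C)}$, such that for any $h,h'\in U$,
\[\Lambda_{h'}=\Lambda_hs\quad\text{with $s$ symplectic and $F_\infty$-linear},\qquad\|s-1\|\leq Y^{-C}.\]
For $\kappa$ sufficiently small, we have $\vol U\geq N^{-1/2}$.

The map $hsh'^{-1}$ preserves the lattice $\Lambda_1$. It is therefore the archimedean component of a symplectic automorphism $\gamma$ of $\W$ with $\Omega\gamma=\Omega$. Let $k$ lie in the support of the $m$-fold convolution of $\nu$. Then $k$ has size $Y^{O(1)}$, so $s_k:=k^{-1}sk$ satisfies $\|s_k-1\|\leq Y^{-10}$ if $C$ is large enough. Furthermore,
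\[(w\gamma)_\infty h'k=w_\infty hk\,s_k,\qquad\Lambda_{h'k}=\Lambda_{hk}s_k.\]
Applying $s_k$ changes $\Psi$ by a factor $1+O(Y^{-10})$, and it changes the sum in the definition of $f_A$ by $O(Y^{-10}q^{8n}\Psi)$. Thus the substitution $w\mapsto w\gamma$ gives
\[f_A(h'k)=f_{A^\gamma}(hk)+O(Y^{-8}),\qquad A\in\mathscr A.\]
We average over $k$ and use \eqref{generic} at $h$ and $h'$. This proves (a) for every pair $h,h'\in U$.

\emph{Step 3: choice of the pair.} Let $\mg=\mathfrak{sl}_2(F)$, viewed in $\mathfrak{sp}(\W)$, and let $E$ run through the basis $\sm0100$, $\sm100{-1}$, $\sm00{\N(\mn\md)}0$. These matrices map $\Omega$ into itself. Suppose that all nine forms \eqref{Sdef} are multiples of $\det$.

The map $Z\mapsto\langle wZ,w\rangle$ identifies $\mathfrak{sp}(\W)$ with the space of quadratic forms on $\W$, which decomposes as
\[\bigl(\mathrm{Sym}^2\V^\ast\otimes\mathrm{Sym}^2F^2\bigr)\oplus\textstyle\bigwedge^2\V^\ast.\]
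Here $\mg$ corresponds to $\det\otimes\,\mathrm{Sym}^2F^2$, and the second summand corresponds to $\mathfrak{so}(\V)$. The first component of a quadratic form is determined by its values on the vectors $x\otimes r$ for our three choices of $r$. Hence $\gamma^{-1}\mg\gamma\subseteq\mg\oplus\mathfrak{so}(\V)$, and consequently
\[s^{-1}\mg_\infty s\subseteq\mg_\infty\oplus\mathfrak{so}(\V)_\infty.\]
The second component of $Z\mapsto s^{-1}Zs$ is a Lie algebra homomorphism $\iota$ on $\mg_\infty$, of norm $O(Y^{-C})$. Since $\mg_\infty=[\mg_\infty,\mg_\infty]$, we have $\|\iota\|\ll\|\iota\|^2$, and so $\iota=0$.

It follows that $\gamma$ normalizes the algebra $\M_2(F)$ generated by $\mg$. It then also normalizes $\mathcal O:=\{Z\in\M_2(F):\Omega Z\subseteq\Omega\}$, which is an Eichler order of level $\mn$ with norm one group $\Gamma$. By the Skolem--Noether theorem, $\gamma$ acts on $\M_2(F)$ as an element $\sigma$ of the normalizer of $\mathcal O$ in $\PGL_2(F)$. Moreover, $h^{-1}\sigma h'$ is close to the identity in $\PGL_2(F_\infty)$, because it acts on $\M_2(F_\infty)$ as $s$ does. The index of the image of $\Gamma$ in this normalizer is at most a constant times the number of divisors of $\mn$. For fixed $h$, these conditions confine $h'$ to a set of measure $\lle1/N$. As $\vol U\geq N^{-1/2}$, we can choose $h'\in U$ outside this set. Then one of the nine forms, say $S$, is not a multiple of $\det$.

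\emph{Step 4: reduction modulo primes.} By the proof of Lemma~\ref{boxlemma}, the lattice $\{x\in\V:x\fin\in R\}$ has a $\ZZ$-basis of vectors of length $N^{O(1)}$. Among these vectors and their pairwise sums we find $x$ and $y$ with
\[S(x)\det y-S(y)\det x\neq0.\]
This number lies in $\md^{-1}$. Its norm is $N^{O(1)}$, because $hsh'^{-1}$ and its inverse have size $N^{O(1)}$. So it is divisible by only $O(1/\kappa)$ primes in $\Pp$, and (b) follows.
\end{proof}

We fix $\gamma$ and $S$ as in the lemma, and we denote by $\Pp'\subseteq\Pp$ the set of primes for which (b) holds. We now translate the symmetry into a statement about theta series. We call a function a \emph{modification} of $\Phi$ if it is obtained by replacing the factor $\one_{R_\ml}$, at no more than two primes $\ml\in\Pp$, with a function bounded by $1$ on $\ml^{-2}R_\ml/\ml^2R_\ml$. For two modifications that involve at most two primes altogether, the finite factor $A$ of \eqref{ambiguity} is admissible, and $\|A\|_\infty\ll L^{16}$. By \eqref{square},
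\[\mathcal Q(\Phi_1,\Phi_2):=\int_{[G]}\chi(h)\,\Theta(h;\Phi_1)\overline{\Theta(h;\Phi_2)}\,dh=\mu(A).\]

\begin{lemma}\label{multiplier}
Let $\ml\in\Pp'$ and $j\in\{1,2\}$. Let $\Phi_1,\Phi_2$ be as above, and suppose that their $\ml$-components are functions on $\ml^{-j}R_\ml/\ml^jR_\ml$. For $t\in\mo_\ml$ put $e_t(x):=\psi(t\varpi_\ml^{2j-1}S(x_\ml))$. Then
\[\mathcal Q(e_t\Phi_1,e_t\Phi_2)=\mathcal Q(\Phi_1,\Phi_2)+O(L^{16}/Y).\]
\end{lemma}

\begin{proof}
The $\ml$-component of $A$ is a function on $\ml^{-j}\Omega_\ml/\ml^j\Omega_\ml$. The additive group $\mathfrak{sp}(\Omega_\ml/\ml\Omega_\ml)$ acts on this module through $\tau_Z:=1+\varpi_\ml^{2j-1}Z$. For $Z_0\in\mathfrak{sl}_2(\mo/\ml)$, the map $\tau_{Z_0}$ is induced by an element of $G(\mo_\ml)$, so it preserves $\mu$. Now take
\[Z=k^{-1}\gamma^{-1}Z_0\gamma k,\qquad k\in G(\mo_\ml).\]
Two applications of Lemma~\ref{symmetry}(a) show that $\tau_Z$ preserves $\mu$ up to an error $2\|A\|_\infty/Y$. Note here that $\gamma$ and $\gamma^{-1}$ cancel at the places other than $\ml$. Every element of the span $\mathfrak s$ of these $Z$ is a sum of at most $36$ of them. Hence $\tau_Z$ preserves $\mu$ up to $O(L^{16}/Y)$ for all $Z\in\mathfrak s$.

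We view $\mathfrak s$ as an $\SL_2(\mo/\ml)$-invariant space of quadratic forms in $[x,x']$. Moving $r$ to $(1,0)$, we see that $\mathfrak s$ contains a form whose restriction to $x'=0$ is $S$. Under $[x,x']\mapsto[cx,x'/c]$, this form splits into parts of weights $c^2$, $1$ and $c^{-2}$. These characters are distinct because $\N\ml>5$. Therefore $\mathfrak s$ contains the form $[x,x']\mapsto S(x)$ itself.

Define $S^\ast$ by $(S^\ast x,y)=S(x+y)-S(x)-S(y)$. The map $[x,x']\mapsto[0,tS^\ast x]$ corresponds to the form $-2tS(x)$, so it lies in $\mathfrak s$. By \eqref{ambiguity}, multiplying both functions by $e_t$ replaces $A[x,x']$ with $A[x,x'+t\varpi_\ml^{2j-1}S^\ast x_\ml]$. The lemma follows.
\end{proof}

\section{The amplifier}

\subsection{Construction and orthogonality}
Let $\ml\in\Pp'$, and write $\ell:=\N\ml$ and $\varpi:=\varpi_\ml$. In the spirit of \cite{DFI,IS}, we use one of two Hecke operators according to the size of the eigenvalue. Put $j:=1$ if $|\lambda(\ml)^2-1|\geq1/4$, and $j:=2$ otherwise. We consider the sets
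\[D_\ml:=\{x\in\ml^{-j}R_\ml:\det x\in\mo_\ml\},\qquad D_\ml':=\{x\in D_\ml:S(\varpi^jx)\in\mo_\ml^\times\},\]
both of which are invariant under $\ml^jR_\ml$. Let $\Phi_\ml$ and $\Phi_\ml'$ be the modifications of $\Phi$ whose $\ml$-components are $\ell^{-j}\one_{D_\ml}$ and $\ell^{-j}\one_{D_\ml'}$. Our amplifier is built from the theta series
\[\Theta_\ml(h):=\Theta(h;\Phi_\ml').\]

\begin{lemma}\label{bessel}
We have $\sum_{\ml\in\Pp'}|J(\Phi_\ml')|\lle L^{31/32}$.
\end{lemma}

\begin{proof}
The multipliers $e_t$ of Lemma~\ref{multiplier} are identically $1$ on $R_\ml$ and on $D_\ml\setminus D_\ml'$. Their average over $t$ vanishes on $D_\ml'$. Averaging that lemma over $t$, we obtain for distinct $\ml,\mm\in\Pp'$
\[\mathcal Q(\Phi_\ml',\Phi_\mm')\ll L^{16}/Y,\qquad\mathcal Q(\Phi_\ml',\Phi_\ml-\Phi_\ml')\ll L^{16}/Y.\]
As $\mathcal Q$ is positive semidefinite, the second bound gives
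\[\mathcal Q(\Phi_\ml',\Phi_\ml')\leq\mathcal Q(\Phi_\ml,\Phi_\ml)+O(L^{16}/Y).\]

To estimate the right hand side, we note that by \eqref{weil},
\[\Theta(\,\cdot\,;\Phi_\ml)=\ell^j\,\mathcal U\Theta,\qquad\mathcal U:=\int_{\mo_\ml}\Rr\Bigl(u(b)\sm{\varpi^j}00{\varpi^{-j}}\Bigr)\,db.\]
For a $G(\mo_\ml)$-invariant $f\in L_0^2([G])$, the bound \eqref{coefficient} gives
\[\ell^{2j}\|\mathcal Uf\|_2^2=\ell^{2j}\int_{\mo_\ml}\bigl\langle\Rr(u(b\varpi^{-2j}))f,f\bigr\rangle\,db\ll\ell^{4j\vartheta}\|f\|_2^2\ll L^{7/8}\|f\|_2^2.\]
The translations in $\mathcal U$ increase $\Psi$ by a factor $O(\ell^{16n})$ at most. On the support of $\chi$ we may therefore replace $\Theta$ by $\Theta^\circ:=\Theta\cdot\one_{\Psi\leq Y^2}$. By Lemma~\ref{tail}, we have $\|\Theta^\circ\|_2^2\lle\Delta^4$.

The mean of $\Theta^\circ$ is small by our choice of $\Phi_\infty$. Indeed, $\Theta=\Theta^\flat-\Rr(\nu)\Theta^\flat$ with $|\Theta^\flat|^2\ll\Psi$, and the function $(1-\Rr(\nu))\one_{\Psi\leq Y^2}$ is supported where $\Psi\asymp Y^2$. Hence
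\[\int_{[G]}\Theta^\circ\ll Y\vol\{\Psi\gg Y^2\}\lle\Delta^4/Y.\]
It follows that $\mathcal Q(\Phi_\ml,\Phi_\ml)\lle\Delta^4L^{7/8}$.

Choose complex numbers $c_\ml$ of modulus $1$ with $c_\ml J(\Phi_\ml')=|J(\Phi_\ml')|$. By the Cauchy--Schwarz inequality, the bounds above and \eqref{bulk},
\[\int_{[G]}\chi\,\tilde\phi\sum_{\ml\in\Pp'}c_\ml\Theta_\ml\lle\bigl(\Delta^4L^{15/8}\bigr)^{1/2}\leq L^{31/32}.\]
Finally, \eqref{square} gives $|\Theta_\ml|^2\ll L^{16n+16}\Psi$. By Lemma~\ref{tail}, the same integral with $1-\chi$ in place of $\chi$ is $\lle L^{8n+9}\Delta^3Y^{-1/16}\leq1$.
\end{proof}

\subsection{Pairing with the newform}
Let $\T_\ml$ be the operator that averages a function on $X/K_0$ over the $\ell+1$ Hecke neighbors at $\ml$.

\begin{lemma}\label{pairing}
For $\ml\in\Pp'$ we have
\[|\phi(g)|^2\ll|J(\Phi_\ml')/c_\phi|+\|\phi\|_\infty\,(\T_\ml|\phi|)(g)+L^{-1/2}\|\phi\|_\infty^2.\]
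\end{lemma}

\begin{proof}
Consider the Bruhat--Tits tree at $\ml$. We represent a vertex $z$ at distance $i$ from the root by $\alpha_z=k_za(\varpi^i)$ with $k_z\in G(\mo_\ml)$. We write $\phi(z):=\phi(g\alpha_z)$, and we denote the parent of $z$ by $z^-$. For two vertices at the same distance $i$, let
\[R[z_1,z_2]:=\alpha_{z_1}R_\ml\alpha_{z_2}^{-1}=k_{z_1}\begin{pmatrix}\mo_\ml&\ml^i\mo_\ml\\\ml^{-i}\mo_\ml&\mo_\ml\end{pmatrix}k_{z_2}^{-1}.\]
By Lemma~\ref{thetalemma}, using the characteristic function of $R[z_1,z_2]$ as the $\ml$-component of $\Phi$ gives $J=c_\phi\phi(z_1)\phi(z_2)$.

Put $M:=R[z_1,z_2]$ and $M^-:=R[z_1^-,z_2^-]$. We claim that
\begin{equation}\label{average}
\int_{G(\mo_\ml)}\omega(k)\one_{M\cap M^-}\,dk=\frac{\one_M+\one_{M^-}}{\ell+1}.
\end{equation}
After a substitution $x\mapsto g_1^{-1}xg_2$, we may assume that $M^-=R_\ml$ and $M=a(\varpi)R_\ml a(\varpi)^{-1}$. The partial Fourier transforms of $\one_{M\cap M^-}$, $\one_M$ and $\one_{M^-}$ then all restrict the second column to $\mo_\ml^2$. In the first column they equal
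\[\ell^{-1}\one_{\ml^{-1}\mo_\ml\times\mo_\ml},\qquad\ell^{-1}\one_{\ml^{-1}\mo_\ml^2},\qquad\one_{\mo_\ml^2}.\]
Now \eqref{average} follows by averaging over the $\ell+1$ lines modulo $\ml$. Since $\tilde\phi$ is $G(\mo_\ml)$-invariant, the $\ml$-component $\one_{M\setminus M^-}$ gives
\begin{equation}\label{layer}
J=c_\phi\,\frac{\ell\phi(z_1)\phi(z_2)-\phi(z_1^-)\phi(z_2^-)}{\ell+1}.
\end{equation}

By the theory of elementary divisors, the sets $M\setminus M^-$ with $z_1,z_2$ at distance $j$ form a partition of $D_\ml\setminus\ml^{1-j}R_\ml$. Indeed, $z_1$ and $z_2$ record the image and the kernel of $\varpi^jx$ modulo $\ml^j$. On $M\setminus M^-$, the matrix $\varpi^jx$ is congruent modulo $\ml$ to a unit multiple of $k_{z_1}\sm0010k_{z_2}^{-1}$. Up to scaling, this depends only on the first steps from the root towards $z_1$ and $z_2$.

Let $\mathcal Z\subseteq\mathbb P^1(\mo/\ml)\times\mathbb P^1(\mo/\ml)$ be the set of pairs of first steps at which $S$ vanishes modulo $\ml$. Since $\ml\in\Pp'$, this is the zero set of a nonzero form of bidegree $(2,2)$. So apart from at most two exceptions, each fiber of $\mathcal Z$ over the first factor has at most two points.

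The sum of $\phi$ over the neighbors of a vertex $z$ is $\lambda\sqrt\ell\,\phi(z)$, where $\lambda:=\lambda(\ml)$. Summing \eqref{layer}, we obtain
\[\frac{J(\Phi_\ml')}{c_\phi}=\frac1{\ell+1}\sum_{(z_1,z_2)\notin\mathcal Z}b_j(z_1,z_2),\]
where $z_1$ and $z_2$ now run through the neighbors of the root, and
\begin{align*}
b_1(z_1,z_2)&:=\phi(z_1)\phi(z_2)-\phi(g)^2/\ell,\\
b_2(z_1,z_2)&:=\bigl(\lambda\phi(z_1)-\phi(g)/\sqrt\ell\bigr)\bigl(\lambda\phi(z_2)-\phi(g)/\sqrt\ell\bigr)-\phi(z_1)\phi(z_2).
\end{align*}
If we include the pairs in $\mathcal Z$, then the right hand side becomes $\frac\ell{\ell+1}\phi(g)^2$ times
\[\lambda^2-(1+1/\ell)^2\quad\text{for $j=1$},\qquad(\lambda^2-1-1/\ell)^2-\lambda^2\quad\text{for $j=2$}.\]
By the choice of $j$, this factor is $\gg1$ in absolute value. As for the added terms, we have $\#\mathcal Z\leq4(\ell+1)$ and
\[\frac1{\ell+1}\sum_{(z_1,z_2)\in\mathcal Z}|\phi(z_1)\phi(z_2)|\leq4\|\phi\|_\infty(\T_\ml|\phi|)(g).\]
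Since $\lambda\ll1$ when $j=2$, the lemma follows.
\end{proof}

\section{The endgame}

Let $\T$ be the average of the operators $\T_\ml$ over all $\ml\in\Pp$. Unlike $\gamma$, $S$ and $\Pp'$, it does not depend on the point $g$.

\begin{lemma}\label{submean}
For every $g\in\GL_2(\Aa)$ we have
\[|\phi(g)|^2\ll\|\phi\|_\infty\,(\T|\phi|)(g)+L^{-1/2}\|\phi\|_\infty^2+N^{1/2}L^{-1/65}.\]
\end{lemma}

\begin{proof}
If \eqref{bulk} fails, then $|\phi(g)|^2\lle N^{1/2}L^{-1/64}$ by Lemma~\ref{fourierlemma}. Otherwise we average Lemma~\ref{pairing} over $\Pp'$. By Lemmata~\ref{thetalemma} and \ref{bessel}, its first term contributes $\lle N^{1/2}L^{-1/32}$. In its second term we extend the average to $\Pp$ by positivity. As $L$ is a fixed power of $N$, the factors $N^\eps$ can be absorbed.
\end{proof}

We now prove Theorem~\ref{main} with $\delta:=\kappa/200$. Suppose that $\|\phi\|_\infty\geq N^{1/4}L^{-1/200}$, and put $f:=|\phi|/\|\phi\|_\infty$. Lemma~\ref{submean} gives the pointwise bound
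\[f^2\ll\T f+L^{-1/200}.\]
Since $\T$ is an averaging operator, we have $(\T^if)^2\leq\T^i(f^2)$. By induction,
\[f^{2^i}\ll_i\T^if+L^{-1/200},\qquad i\geq1.\]
We take $i:=\lceil6/\kappa\rceil$, and we choose $g_0$ with $f(g_0)=1$. Then $(\T^if)(g_0)\gg1$.

By \eqref{beta}, the function $f$ is Lipschitz with constant $O(1)$ under right translations by $G(F_\infty)$. These translations commute with $\T$, so $\T^if\gg1$ on $g_0UK_0$ for a fixed neighborhood $U$ of the identity in $\PGL_2(F_\infty)$. By Lemma~\ref{fourierlemma} we have $\height(g_0)\leq N$. Reduction theory then shows that $g_0UK_0$ maps into $X$ with multiplicity $O(N)$, so its image has measure $\gg N^{-3}$.

Write $f=f_0+f_1$, where $f_0$ is the orthogonal projection onto the span of the $O(1)$ characters in $L^2(X/K_0)$. Then
\[\|\T^if_0\|_\infty\ll\|f\|_2=\|\phi\|_\infty^{-1}\leq N^{-1/5}.\]
Hence $\T^if_1\gg1$ on $g_0UK_0$, and $\|\T^if_1\|_2\gg N^{-3/2}$. On the other hand, $\T$ has norm at most $2L^{\vartheta-1/2}\leq L^{-1/3}$ on the orthogonal complement of the characters. This gives $\|\T^if_1\|_2\leq L^{-i/3}\leq N^{-2}$, a contradiction for large $N$. Theorem~\ref{main} is proved.

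It remains to deduce Corollary~\ref{wilton}. Let $f$ now be the holomorphic newform in that statement. By Theorem~\ref{main} and \eqref{rho}, there is an absolute $\delta'>0$ such that
\[y^{k/2}|f(x+iy)|\ll_kN^{1/4-\delta'}\]
on the upper half-plane. Therefore, for an integer $M\geq1$,
\begin{align*}
\sum_{m\leq M}\lambda(m)m^{\frac{k-1}2}e^{2\pi im\alpha}&=\int_0^1f\Bigl(\alpha+x+\frac iM\Bigr)\sum_{m\leq M}e^{-2\pi im(x+i/M)}\,dx\\
&\ll_kN^{1/4-\delta'}M^{k/2}\log(2M),
\end{align*}
and partial summation gives the first bound.

For $k=2$ we integrate along the line $a/c+iy$. The range $y\geq1$ contributes $O(1)$ by the Fourier expansion. So does the range $y\leq1/(c^2N)$, after applying an Atkin--Lehner operator that sends $a/c$ to $\infty$. The remaining range contributes $O(N^{1/4-\delta'}\log(c^2N))$. Corollary~\ref{wilton} follows with any $\delta<\delta'$.

\end{document}
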